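\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\defe}{def}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\Ko}{\mathsf{K}}

\begin{document}
\title[Domino strata in affine Deligne-Lusztig varieties]{The dimension of domino strata in affine Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A lattice in an isocrystal determines a torsion $F$-gauge, its domino, which generalizes the Artin invariant of a supersingular K3 surface. We determine which dominoes occur for given Hodge and Newton polygons, and prove a dimension formula for the resulting strata of affine Deligne-Lusztig varieties for $GL_h$. We deduce that the orbits of irreducible components, graded by the length of their generic domino, are counted by a Kostka-Foulkes polynomial. This refines Rapoport's dimension formula and gives a $q$-analogue of the Chen-Zhu formula.
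\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of any characteristic, with uniformizer $t$ and residue field $\mathbb{F}_q$. Let $L$ be the completion of its maximal unramified extension, with valuation ring $\cO$, residue field $k$ and Frobenius $\sigma$.

Let $G=GL_h$ and $b\in G(L)$. We consider the isocrystal $N=L^h$ with Frobenius $\Phi=b\sigma$, its Newton point $\nu$, and its automorphism group $J$. A lattice $M\subset N$ has \emph{Hodge type} $\mu=(\mu_1\geq\dotsb\geq\mu_h)$ if it has a basis $(e_l)$ such that $(t^{-\mu_l}\Phi e_l)$ is again a basis of $M$. These lattices are the points of the affine Deligne-Lusztig variety $X_\mu(b)$. It is nonempty if and only if $\nu\preceq\mu$, and then its dimension is given by Rapoport's formula
$$d(b,\mu)=\langle\rho,\mu-\nu\rangle-\tfrac12\defe(b).$$
Here $2\rho$ is the sum of the positive roots, and $\defe(b)$ is $h$ minus the number of simple summands of $N$.

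There is a smallest integral dominant coweight $\lambda$ with $\nu\preceq\lambda$. We call the lattices in $X_\lambda(b)$ \emph{tight}. Every lattice $M$ contains a largest tight lattice $\Lambda=\Lambda(M)$. Let $M^i=M\cap t^i\Phi^{-1}M$ be the Nygaard filtration. The quotients $M^i/\Lambda^i$ form a torsion $F$-gauge $D(M)$, that is, a graded module over $\cO[u,v]/(uv-t)$ with a Frobenius structure. It satisfies a positivity condition which does not refer to $b$ or $\mu$, and we call such gauges \emph{dominoes} (Definition \ref{defdom}). If $M$ is the second crystalline cohomology of a supersingular K3 surface, then $\Lambda(M)$ is spanned by the Tate classes, and the length of $M/\Lambda(M)$ is the Artin invariant \cite{Ogus}.

For a domino $D$ let $\ell(D)$ be the length of $D^i$ for $|i|\gg0$, let $T_i(D)=\ell(D)-\len D^i$, and let $\gamma_i(D)$ be the number of elements of degree $i$ in a minimal system of homogeneous generators. Let $m_i(\mu)$ be the multiplicity of $i$ in $\mu$, and let $c_i(\mu)=\sum_l\max(0,i-\mu_l)$. We study the strata
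$$X_\mu(b)_D=\{M\in X_\mu(b)\mid D(M)\cong D\}.$$

\begin{thm}\label{thm1}
Let $\nu\preceq\mu$ and let $D$ be a domino. Then $X_\mu(b)_D$ is nonempty if and only if
\begin{equation}\label{cond}
T_i(D)=c_i(\mu)-c_i(\lambda)\quad\text{and}\quad\gamma_i(D)\leq m_i(\mu)\qquad\text{for all }i\in\mathbb{Z}.
\end{equation}
In this case
$$\dim X_\mu(b)_D=d(b,\mu)+\frac12\sum_i\bigl(T_i(D)-T_{i-1}(D)\bigr)^2-\dim\Aut(D).$$
\end{thm}

Thus both the list of strata and their codimensions depend on $b$ only through $\lambda$. For an irreducible component $Z$ of $X_\mu(b)$ let $\ell(Z)$ be the length of $M/\Lambda(M)$ for general $M\in Z$. Let $\Ko_{\mu\lambda}(z)$ be the Kostka-Foulkes polynomial, which is Lusztig's $q$-analogue \cite{Lusztig1} of the multiplicity of the weight $\lambda$ in the irreducible representation $V_\mu$ of $GL_h(\mathbb{C})$.

\begin{thm}\label{thm2}
Let $\nu\preceq\mu$. There is a finite set $\mathcal{B}(\mu,\lambda)$ of families of dominoes, depending only on $\mu$ and $\lambda$, such that $M\mapsto(\Lambda(M),D(M))$ induces a $J$-equivariant bijection
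$$\Irr X_\mu(b)\cong\Irr X_\lambda(b)\times\mathcal{B}(\mu,\lambda),$$
with trivial action on the last factor. Furthermore,
$$\sum_{Z\in J\backslash\Irr X_\mu(b)}z^{\ell(Z)}=\Ko_{\mu\lambda}(z).$$
\end{thm}

The nonemptiness criterion for $X_\mu(b)$ is Mazur's inequality together with its converse by Kottwitz and Rapoport \cite{KR}. The dimension formula was reduced to superbasic $b$ in \cite{GHKR} and proved in that case by Viehmann \cite{V1}; for mixed characteristic see \cite{Zhu}. Viehmann also observed that $J$ can have several orbits on $\Irr X_\mu(b)$. Chen and Zhu conjectured that the number of orbits is a weight multiplicity. After the cases treated in \cite{HaV} and \cite{XZ}, this was shown by Nie \cite{Nie} and by Zhou and Zhu \cite{ZZ}. For $GL_h$ it is the case $z=1$ of Theorem \ref{thm2}. Recent work on components in the affine flag variety and on another stratification of $X_\mu(b)$ can be found in \cite{Sad} and \cite{Shi}.

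Dominoes go back to Illusie and Raynaud \cite{IR}. The theory of $F$-gauges, and the idea of separating a gauge into a Hodge-Witt part and a domino part, are due to Ekedahl \cite{Ek}; see also \cite{FJ}. Our definitions are modelled on his, and the equalities in (\ref{cond}) correspond to Crew's formula \cite{Crew}. We do not use the comparison with de Rham-Witt cohomology. The relations defining a gauge resemble those of Lusztig's nilpotent quiver varieties \cite{Lusztig2}, and this analogy suggested the shape of Theorem \ref{thm1}. Theorem \ref{thm2} gives a geometric counterpart of the charge statistic of Lascoux and Sch\"utzenberger \cite[III.6]{Mac}. A different geometric approach to charge is in \cite{Pat}. Our results are limited to $GL_h$, and the proofs use the known results collected in Theorem \ref{known}.

The proof proceeds as follows. For a tight lattice $\Lambda$, the extensions of a domino $D$ by $\Lambda$ form a connected unipotent group, whose dimension we compute by duality. The extensions that come from lattices are those for which certain linear maps are injective. The main step shows that for suitable $\Lambda$ this holds generically whenever the dimensions allow it. For Theorem \ref{thm2} we count isogenies between $F$-crystals in two ways. The result is the orthogonality relation that characterizes the Kostka-Foulkes polynomials.

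As an application we obtain the optimal bound $\langle\rho,\mu-\lambda\rangle$ for the length of an isogeny that makes a lattice of Hodge type $\mu$ tight.

\section{Notation and conventions}
All varieties and algebraic groups are taken over $k$ and are replaced by their perfections. In particular an $\cO$-module of length $n$ is a unipotent algebraic group with underlying variety $\mathbb{A}^n$. Let $M_0=\cO^h$ and $K=G(\cO)$, and let $X=G(L)/K$ be the affine Grassmannian, as constructed in \cite{Zhu}, \cite{BS} if $F$ has characteristic $0$.

For integral dominant coweights with the same sum, $\mu'\preceq\mu$ holds if and only if $c_i(\mu')\leq c_i(\mu)$ for all $i$. We have $m_i=c_{i-1}-2c_i+c_{i+1}$. The coweight $\lambda$ is obtained from $\nu$ by replacing, for each integer $i$, the entries in the open interval $(i,i+1)$ by entries $i$ and $i+1$ with the same sum. Hence $c_i(\lambda)=c_i(\nu)$ for all $i\in\mathbb{Z}$. If $M$ has Hodge type $\mu$ and $(e_l)$ is a basis as in the introduction, then
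\begin{equation}\label{nyg}
M^i=\bigoplus_lt^{\max(0,i-\mu_l)}\cO e_l,\qquad\len(M/M^i)=c_i(\mu)\geq c_i(\lambda).
\end{equation}
The inequality is Mazur's. It is an equality for all $i$ if and only if $M$ is tight.

Let $a_i=c_i(\mu)-c_{i-1}(\mu)$. Then $\langle2\rho,\mu\rangle=\sum_ia_i(h-a_i)$. With $T_i=c_i(\mu)-c_i(\lambda)$, summation by parts gives
\begin{equation}\label{quad}
\sum_im_i(\lambda)T_i=\langle\rho,\mu-\lambda\rangle+\frac12\sum_i(T_i-T_{i-1})^2.
\end{equation}

Let $K^{(r)}\subset K$ be the $r$-th congruence subgroup. A bounded subset of $G(L)\times X^a$ is \emph{admissible} if for some $r$ it is the inverse image of a constructible subset $S$ of $G(L)/K^{(r)}\times X^a$. Its dimension is defined as $\dim S-\dim K/K^{(r)}$, and its irreducible components are those of $S$. We write $[b]$ for the $\sigma$-conjugacy class of $b$.

\begin{thm}\label{known}
Let $\nu\preceq\mu$.
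\begin{enumerate}
\item $X_\mu(b)$ is nonempty, locally of finite type, and equidimensional of dimension $d(b,\mu)$ \textup{(\cite{KR}, \cite{GHKR}, \cite{V1}, \cite{Zhu}, \cite{HV}, \cite{Tak})}.
\item $J$ has finitely many orbits on $\Irr X_\mu(b)$, and one orbit on $\Irr X_\lambda(b)$ \textup{(\cite{Nie}, \cite{ZZ})}.
\item $[b]\cap Kt^\mu K$ is admissible of dimension $d(b,\mu)+\langle2\rho,\nu\rangle$ \textup{(\cite{V2}, \cite[Theorem 2.23]{He})}.
\item If $\nu$ is integral, every tight lattice has a basis with $\Phi e_l=t^{\nu_l}e_l$ \textup{(\cite[1.6]{Katz})}.
\end{enumerate}
\end{thm}
For (2), note that the weight occurring in the Chen-Zhu formula is a permutation of $\lambda$.

\section{Dominoes}
In this section we define the invariants $\Lambda(M)$ and $D(M)$. Let $A=\cO[u,v]/(uv-t)$, graded by $\deg u=1$ and $\deg v=-1$. For a graded $A$-module $D$ let $D^{\infty}=\varinjlim_uD^i$ and $D^{-\infty}=\varinjlim_vD^i$.

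\begin{definition}\label{defdom}
\begin{enumerate}
\item A \emph{gauge} is a graded $A$-module $D$ together with a $\sigma$-linear bijection $D^\infty\to D^{-\infty}$. It is \emph{finite} if it is finitely generated and killed by a power of $t$. In that case let $\ell(D)=\len D^{-\infty}$ and $T_i(D)=\ell(D)-\len D^i$.
\item A \emph{domino} is a finite gauge such that for every nonzero subgauge $D'$ the numbers $T_i(D')$ are nonnegative and not all zero.
\end{enumerate}
\end{definition}
Gauges form an abelian category. Each $D^i$ has a linear map $\iota$ and a $\sigma$-linear map $\varphi$ to $D^{-\infty}$, the latter through $D^\infty$. They satisfy
\begin{equation}\label{rel}
\iota v=\iota,\qquad\iota u=t\iota,\qquad\varphi u=\varphi,\qquad\varphi v=t\varphi.
\end{equation}
For a finite gauge, $u$ is bijective in large degrees and $v$ is bijective in small degrees. Thus almost all $T_i$ vanish.

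A lattice $M$ defines the gauge $\wt M=\bigoplus_iM^i$, where $v$ and $\iota$ are the inclusions, $u=t$, and $\varphi=t^{-i}\Phi$ on $M^i$. By (\ref{nyg}) it is a free $A$-module on the elements $e_l\in M^{\mu_l}$. The same formulas define a gauge $\wt N$ which is $N$ in each degree. For a lattice $\Lambda$ we put $Q_\Lambda=\wt N/\wt\Lambda$.

\begin{lemma}\label{lemcore}
\begin{enumerate}
\item Every lattice $M$ contains a largest tight lattice $\Lambda(M)$.
\item If $\Lambda$ is tight and $D$ is a domino, then $\Hom(\wt\Lambda,D)=0$.
\item Let $\Lambda\subseteq M$ be tight. Then $\wt M/\wt\Lambda$ is a domino if and only if $\Lambda=\Lambda(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(\Lambda+\Lambda')^i\supseteq\Lambda^i+\Lambda'^i$ and $(\Lambda\cap\Lambda')^i=\Lambda^i\cap\Lambda'^i$. Hence the function $f_i(\Lambda)=\len(\Lambda/\Lambda^i)$ satisfies
$$f_i(\Lambda+\Lambda')+f_i(\Lambda\cap\Lambda')\leq f_i(\Lambda)+f_i(\Lambda').$$
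By (\ref{nyg}) a sum of two tight lattices is tight. As $M$ contains a multiple of any tight lattice, (1) follows.

Let $P\subset\wt N$ be a finitely generated subgauge such that $M'=P^{-\infty}$ is a lattice. Then $P\subseteq\wt{M'}$. Therefore $\len(M'/P^i)\geq c_i(\lambda)$, with equality for all $i$ if and only if $M'$ is tight and $P=\wt{M'}$.

If $P\subseteq\wt\Lambda$, we obtain $T_i(\wt\Lambda/P)=c_i(\lambda)-\len(M'/P^i)\leq0$. So no nonzero quotient of $\wt\Lambda$ embeds into a domino, which is (2). If $\wt\Lambda\subseteq P\subseteq\wt M$, we obtain $T_i(P/\wt\Lambda)\geq0$. These numbers all vanish if and only if $P=\wt{M'}$ for a tight lattice $M'$ between $\Lambda$ and $M$. This proves (3).
\end{proof}

We define $D(M)=\wt M/\wt{\Lambda(M)}$. If $M\in X_\mu(b)$, then $D(M)$ satisfies (\ref{cond}), by (\ref{nyg}) and because it is a quotient of $\wt M$.

For any gauge $D$ let $H^0_i(D)$, $H^1_i(D)$, $H^2_i(D)$ be the cohomology groups of the Koszul complex
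$$D^i\xrightarrow{\ d\mapsto(vd,ud)\ }D^{i-1}\oplus D^{i+1}\xrightarrow{\ (x,y)\mapsto ux-vy\ }D^i.$$
They are $k$-vector spaces. If $D$ is finite, then $\dim H^2_i(D)=\gamma_i(D)$ and
\begin{equation}\label{euler}
\dim H^0_i(D)-\dim H^1_i(D)+\gamma_i(D)=T_{i-1}(D)-2T_i(D)+T_{i+1}(D).
\end{equation}
A line in $H^0_i(D)$ is a subgauge with $T_i=-1$, so $H^0_i$ vanishes for dominoes. For a domino satisfying (\ref{cond}), equation (\ref{euler}) thus gives
\begin{equation}\label{h1bound}
\dim H^1_i(D)\leq m_i(\lambda).
\end{equation}
The complexes for $\wt N$ are exact, and those for the free module $\wt\Lambda$ have cohomology only in degree $2$. So for tight $\Lambda$,
\begin{equation}\label{hQ}
H^0_i(Q_\Lambda)=0,\qquad H^1_i(Q_\Lambda)\cong H^2_i(\wt\Lambda)\cong k^{m_i(\lambda)}.
\end{equation}

\begin{definition}
A finite gauge is a \emph{Kronecker gauge} if $u$ vanishes and $v$ is bijective on the components of negative degree, and $v$ vanishes and $u$ is bijective on those of positive degree.
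\end{definition}
Such a gauge $U$ is the same as a pair of finite-dimensional vector spaces $U^0$ and $W=U^{-\infty}$ with a linear map $\iota$ and a $\sigma$-linear map $\varphi$ from $U^0$ to $W$. The space $H^1_0(U)$ is the cokernel of $(\iota,\varphi):U^0\to W\oplus W$, where scalars act through $\sigma$ on the second summand.

\begin{ex}\label{exU}
For $j\geq1$ let $U_j$ be the Kronecker gauge where $W$ has basis $x_1,\dotsc,x_j$ and $U^0$ has basis $y_1,\dotsc,y_{j-1}$, with $\iota y_a=x_a$ and $\varphi y_a=x_{a+1}$. Then $H^1_0(U_j)$ has a basis $\epsilon_1,\dotsc,\epsilon_{j+1}$, where $\epsilon_a$ is the class of $(0,x_a)$ for $a\leq j$ and of $(-x_{a-1},0)$ for $a\geq2$.
\end{ex}

\begin{lemma}\label{lemkron}
A Kronecker gauge $U$ which is a domino is a direct sum of gauges $U_j$.
\end{lemma}
\begin{proof}
For a nonzero subspace $V\subseteq U^0$, the pair $(V,\iota V+\varphi V)$ defines a subgauge. Hence $\dim(\iota V+\varphi V)>\dim V$. In particular $\iota$ and $\varphi$ are injective. Consider the partially defined map $\Psi=\varphi\iota^{-1}$ on $W$, and let $W_a$ be the domain of $\Psi^a$. The intersection of the $W_a$ is stable under $\Psi$, so it is zero by the inequality above. For $a\geq1$, the map $\Psi$ induces an injection $W_a/W_{a+1}\to W_{a-1}/W_a$. As for the Jordan normal form, we choose compatible bases of these quotients, starting with the largest $a$. This gives a basis of $W$ made of strings $w,\Psi w,\dotsc,\Psi^{j-1}w$, such that the elements which are not last in their string form a basis of $W_1=\iota U^0$.
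\end{proof}

\section{Extensions of a tight lattice}
In this section we reconstruct $M$ from $\Lambda(M)$ and $D(M)$. Let $\Lambda$ be tight. For a finite gauge $D$ let $\chi(D)=\sum_im_i(\lambda)T_i(D)$.

\begin{prop}\label{propdual}
For every finite gauge $D$,
$$\dim\Hom(D,Q_\Lambda)=\chi(D)+\dim\Hom(\wt\Lambda,D).$$
If $D$ is a domino, then $\Hom(D,Q_\Lambda)$ is connected of dimension $\chi(D)$.
\end{prop}
\begin{proof}
Choose a basis $(e_l)$ of $\Lambda$ such that the vectors $e'_l=t^{-\lambda_l}\Phi e_l=\sum_ng_{nl}e_n$ also form a basis. Let $W=D^{-\infty}$. As $\wt\Lambda$ is free on the $e_l$, the group $\Hom(\wt\Lambda,D)$ is the kernel of
$$\alpha:\bigoplus_lD^{\lambda_l}\to W^h,\qquad\alpha(d)_l=\varphi(d_l)-\sum_ng_{nl}\,\iota(d_n).$$

The map $(\iota,\varphi):Q_\Lambda^i\to(N/\Lambda)^2$ is injective. Thus a morphism $D\to Q_\Lambda$ is the same as a linear map $f:W\to N/\Lambda$ such that $(f\iota d,f\varphi d)$ lies in the image of $Q^i_\Lambda$ for all $i$ and $d\in D^i$. Let $(-)^*=\Hom_\cO(-,L/\cO)$ and write $f=\sum f_ne_n=\sum f'_le'_l$ with $f_n,f'_l\in W^*$. In the $n$-th coordinate the condition reads
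$$t^{\max(0,\lambda_n-i)}\sigma(f_n\iota d)=t^{\max(0,i-\lambda_n)}f'_n\varphi d\qquad(d\in D^i).$$
By (\ref{rel}) it holds for all $i$ if it holds for $i=\lambda_n$. Therefore $\Hom(D,Q_\Lambda)$ is the kernel of
\begin{equation}\label{beta}
\beta:(W^*)^h\to\bigoplus_n(D^{\lambda_n})^*,\qquad\beta(f')_n=\sigma^{-1}f'_n\varphi-\sum_lg_{nl}f'_l\iota.
\end{equation}

Only the $g_{nl}$ modulo a power of $t$ matter. So for sufficiently divisible $s$ all data are defined over the integers of the unramified extension $F_s/F$ of degree $s$. On $\mathbb{F}_{q^s}$-points, evaluation followed by the trace of $F_s/F$ gives perfect pairings with values in $F/\cO_F$. Since the trace is $\sigma$-invariant, $\alpha$ and $\beta$ are adjoint. Thus on these points
$$|\ker\beta|=|\operatorname{coker}\alpha|=q^{s\chi(D)}|\ker\alpha|.$$
A unipotent group $H$ has $|\pi_0(H)|\,q^{s\dim H}$ points for sufficiently divisible $s$. This proves the first assertion. The second follows because $\ker\alpha=0$ by Lemma \ref{lemcore}(2).
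\end{proof}

Let $D$ be a domino. We call $f:D\to Q_\Lambda$ \emph{good} if it is an isomorphism onto $\wt M/\wt\Lambda$ for a lattice $M\supseteq\Lambda$. Then $\Lambda=\Lambda(M)$ and $D\cong D(M)$ by Lemma \ref{lemcore}(3). If $D$ satisfies (\ref{cond}), then $M\in X_\mu(b)$ by (\ref{nyg}).

\begin{lemma}\label{lemgood}
If $H^1_i(f)$ is injective for all $i$, then $f$ is good.
\end{lemma}
\begin{proof}
Let $D'=\ker f$. As $D/D'$ embeds into $Q_\Lambda$, we have $H^0_i(D/D')=0$. Hence $H^1_i(D')$ embeds into the kernel of $H^1_i(f)$, so it vanishes. By (\ref{euler}) the function $i\mapsto T_i(D')$ is convex. It has finite support, so it is zero, and $D'=0$.

Let $P\subset\wt N$ be the inverse image of $f(D)$ and let $M=P^{-\infty}$. The long exact sequence for $0\to\wt\Lambda\to P\to D\to0$ and (\ref{hQ}) identify $H^1_i(P)$ with $\ker H^1_i(f)=0$. Thus $H^0_i(\wt M/P)\cong H^1_i(P)$ vanishes for all $i$. But $\wt M/P$ is a graded $A$-module of finite length. If it were nonzero, it would contain a nonzero homogeneous element killed by $u$ and $v$. Hence $P=\wt M$.
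\end{proof}

\begin{thm}\label{thmex}
There is a tight lattice $\Lambda$ such that every domino $D$ satisfying \textup{(\ref{cond})} has a good morphism to $Q_\Lambda$.
\end{thm}
\begin{proof}
Decompose $N$ into its parts $N_j$ of integral slope $j$ and its parts $N_{(j,j+1)}$ with slopes strictly between $j$ and $j+1$. In $N_j$ choose a lattice $\Lambda_j$ with $\Phi\Lambda_j=t^j\Lambda_j$. Every isocrystal over $L$ has a cyclic vector. Let $\Lambda_{(j,j+1)}$ be generated by a cyclic vector of $N_{(j,j+1)}$ under $t^{-j}\Phi$ and $t^{j+1}\Phi^{-1}$. It is a lattice because both operators are topologically nilpotent, and its Hodge type has entries $j$ and $j+1$. The sum $\Lambda$ of all these lattices is tight. We write $Q=Q_\Lambda$.

The group $\Hom(D,Q)$ is irreducible, the injectivity of $H^1_i(f)$ is an open condition, and almost all $H^1_i(D)$ vanish. By Lemma \ref{lemgood} it is enough to find, for each $i$ separately, an $f$ such that $H^1_i(f)$ is injective. After replacing $\Phi$ by $t^{-i}\Phi$ we may assume $i=0$. Let $E=H^1_0$ and $m=m_0(\lambda)$. By (\ref{h1bound}) and (\ref{hQ}) we have $\dim E(D)\leq m=\dim E(Q)$. Let $I(D)$ be the image of
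$$\Hom(D,Q)\to\Hom_k(E(D),E(Q)).$$
It is a closed connected subgroup, and we have to show that it contains an injective map.

Define $D^+$ by replacing $D^0$ by $\{(x,y)\in D^{-1}\oplus D^1\mid ux=vy\}$, with $v(x,y)=x$ and $u(x,y)=y$. As $H^0_0(D)=0$, this is a gauge containing $D$. The quotient $D^+/D$ is $E(D)$, placed in degree $0$.

\medskip
{\bf Claim 1.} For every domino $D$, the codimension of $I(D)$ is $\dim\Hom(\wt\Lambda,D^+)$.

The construction of $D^+$ is functorial and applies also to $Q$. A morphism $f:D\to Q$ extends uniquely to $D^+\to Q^+$, and the extension has image in $Q$ if and only if $E(f)=0$. So the kernel of $f\mapsto E(f)$ is $\Hom(D^+,Q)$. Since $\chi(D^+)=\chi(D)-m\dim E(D)$, the claim follows from Proposition \ref{propdual}.

\medskip
Let $\theta$ be the bijection of $N$ that is $t\Phi^{-1}$ on $N_{(0,1)}$, multiplication by $t$ on $N_0$, $t\Phi$ on $N_{(-1,0)}$, and the identity on the other summands. It commutes with $\Phi$. The lattices $\theta^{\pm1}\Lambda$ are of the same form as $\Lambda$, so they are tight. We describe $R=\wt\Lambda/\wt{\theta\Lambda}$. It is the sum of three gauges $R_+$, $R_0$, $R_-$, coming from $\Lambda_+=\Lambda_{(0,1)}$, $\Lambda_0$ and $\Lambda_-=\Lambda_{(-1,0)}$. The Nygaard filtrations of these three lattices are
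$$\begin{array}{c|ccc}
&j<0&j=0&j>0\\\hline
\Lambda_+^j&\Lambda_+&\Lambda_+&t^j\Phi^{-1}\Lambda_+\\
\Lambda_0^j&\Lambda_0&\Lambda_0&t^j\Lambda_0\\
\Lambda_-^j&\Lambda_-&\Phi^{-1}\Lambda_-&t^j\Phi^{-1}\Lambda_-.
\end{array}$$
From this we read off that $R$ is a Kronecker gauge and that
\begin{equation}\label{theta}
(\theta\Lambda)^0=t\Lambda^{-1}+\Lambda^1.
\end{equation}
On the remaining summands, (\ref{theta}) holds because their Hodge types have no entry $0$. We also read off the following description.
\begin{itemize}
\item For $R_+$, the map $\iota$ is bijective, and $\varphi\iota^{-1}$ is $\Phi$ on $\Lambda_+/t\Phi^{-1}\Lambda_+$. It is nilpotent and has a cyclic vector.
\item For $R_0$, the map $\iota$ is bijective, and $\varphi\iota^{-1}$ is $\Phi$ on $\Lambda_0/t\Lambda_0$. It is bijective and has a cyclic vector, namely any vector whose coordinates in a $\Phi$-fixed basis are linearly independent over $\mathbb{F}_q$.
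\item For $R_-$, the map $\varphi$ is bijective, and $\iota\varphi^{-1}$ is $\Phi^{-1}$ on $\Lambda_-/t\Phi\Lambda_-$. It is nilpotent and has a cyclic vector.
\end{itemize}
The dimensions $r_+$, $r_0$, $r_-$ of these three spaces add up to $m$.

\medskip
{\bf Claim 2.} There is a Kronecker subgauge $U\subseteq D$ such that $E(U)\to E(D)$ is injective and $I(D)$ consists of all linear maps whose restriction to $E(U)$ lies in $I(U)$.

Let $\psi:\wt\Lambda\to D^+$ be a morphism. Its composition with $D^+\to D^+/D$ vanishes in all nonzero degrees, and hence on (\ref{theta}). So $\psi$ maps $\wt{\theta\Lambda}$ to $D$. By Lemma \ref{lemcore}(2) it kills $\wt{\theta\Lambda}$, and thus factors through $R$.

Let $C\subseteq D^+$ be the sum of the images of all such $\psi$. On $C^j$ with $j>0$, the map $v$ vanishes and $u$ is surjective. As $H^0_j(D)=0$, the map $u$ is also injective there. The same argument applies for $j<0$, so $C$ is a Kronecker gauge. Let $U^j=C^j$ for $j\neq0$, and let
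$$U^0=\{d\in D^0\mid vd\in C^{-1},\ ud\in C^1\}.$$
Then $U$ is a Kronecker subgauge of $D$ with $H^0_0(D/U)=0$. Hence $E(U)\to E(D)$ is injective. Moreover $C\subseteq U^+\subseteq D^+$, so that $\Hom(\wt\Lambda,U^+)=\Hom(\wt\Lambda,D^+)$. By Claim 1, $I(U)$ and $I(D)$ have the same codimension. The inverse image of $I(U)$ under restriction is connected, contains $I(D)$, and has this codimension. It is therefore equal to $I(D)$.

\medskip
{\bf Claim 3.} $I(U)$ contains an injective map.

We may assume $U\neq0$. By Lemma \ref{lemkron} we have $U=\bigoplus_nU_{j_n}$, where $\sum_n(j_n+1)=\dim E(U)\leq m$. For $0\leq c\leq m-1-j$, the shift $x_a\mapsto x_{a+c}$, $y_a\mapsto y_{a+c}$ is a morphism $U_j\to U_{m-1}$ that maps $\epsilon_a$ to $\epsilon_{a+c}$. We choose the shifts for the summands so that these ranges of indices are disjoint. This gives a morphism $U\to U_{m-1}$ which is injective on $E$.

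The subgauge $R'=\wt{\theta^{-1}\Lambda}/\wt\Lambda$ of $Q$ has the same description as $R$. The map $E(R')\to E(Q)$ is injective by (\ref{hQ}) for $\theta^{-1}\Lambda$. It remains to find $U_{m-1}\to R'$ which is injective on $E$. Let $w_+,w_0,w_-$ be cyclic vectors for the three summands of $R'$. The assignment
$$x_a\mapsto(\Phi^{a-1}w_+,\ \Phi^{a-1}w_0,\ \Phi^{-(m-1-a)}w_-)$$
extends to a morphism. We identify $E(R'_+)$ and $E(R'_0)$ with the second summand of $W\oplus W$, and $E(R'_-)$ with the first. Then
$$\epsilon_a\mapsto(\Phi^{a-1}w_+,\ \Phi^{a-1}w_0,\ -\Phi^{-(m-a)}w_-)\qquad(1\leq a\leq m).$$
The first components form a basis for $a\leq r_+$ and vanish for all other $a$. The third components form a basis for $a>m-r_-$ and vanish for all other $a$. For the $r_0$ remaining consecutive indices, the second components form a basis. So the images of the $\epsilon_a$ are linearly independent, and the claim is shown.

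\medskip
Since $\dim E(D)\leq\dim E(Q)$, an injective map in $I(U)$ extends to an injective map on $E(D)$. By Claim 2 the extension lies in $I(D)$.
\end{proof}

\section{The strata of the affine Deligne-Lusztig variety}\label{secstrata}
We now let $\Lambda$ and $D$ vary. The function $\ell(D(M))$ is $J$-invariant and bounded on bounded sets of lattices. By Theorem \ref{known}(2) it is bounded on $X_\mu(b)$. Choose $n$ with $|\mu_l|<n$ for all $l$. By Theorem \ref{thmex} every domino satisfying (\ref{cond}) is of the form $D(M)$ with $M\in X_\mu(b)$. It is therefore determined by the modules $D^{-n},\dotsc,D^n$, the maps $u$ and $v$ between them, and a $\sigma$-linear bijection $D^n\to D^{-n}$. Up to isomorphism there are only finitely many possibilities for these modules.

For fixed modules, the possible maps form an affine variety. The connected group $\Gamma=\prod_{i=-n}^n\Aut_\cO(D^i)$ acts on it, and the orbits are the isomorphism classes. The dominoes satisfying (\ref{cond}) form a constructible subset. Indeed, it is enough to test the condition of Definition \ref{defdom} on the subgauges $\{d\mid\iota d,\varphi d\in W'\}$, where $W'$ runs through the submodules of $D^{-\infty}$. We fix a partition of each of these constructible sets into finitely many $\Gamma$-stable irreducible locally closed subsets $\cR$, and call them \emph{families}. Let $\ell(\cR)$ be the value of $\ell$ on $\cR$, and let
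$$e(\cR)=\dim\cR-\dim\Gamma+\frac12\sum_i(T_i-T_{i-1})^2.$$
These data depend only on $\mu$ and $\lambda$.

\begin{prop}\label{propfam}
Let $Y$ be an irreducible component of $X_\lambda(b)$, and let $\cR$ be a family or a $\Gamma$-orbit in a family. Then
$$S_{Y,\cR}=\{M\in X_\mu(b)\mid\Lambda(M)\in Y,\ D(M)\text{ is isomorphic to a point of }\cR\}$$
is a nonempty irreducible constructible set of dimension $d(b,\mu)+e(\cR)$.
\end{prop}
\begin{proof}
Let $\mathcal{H}$ be the variety of triples $(\Lambda,D,f)$ with $\Lambda\in Y$, $D\in\cR$ and $f\in\Hom(D,Q_\Lambda)$. The Hodge type is constant on $Y$, so locally on $Y$ the basis $(e_l)$ in the proof of Proposition \ref{propdual} can be chosen algebraically. By (\ref{beta}), $\mathcal{H}$ is then defined in an affine space of dimension $h\ell(D)$ over $Y\times\cR$ by $h\ell(D)-\chi$ equations, where $\chi=\chi(D)$. Hence each of its irreducible components has dimension at least $\dim(Y\times\cR)+\chi$. All fibres over $Y\times\cR$ are irreducible of dimension $\chi$. Thus every component is dominant and contains the general fibre. So $\mathcal{H}$ is irreducible of dimension $d(b,\lambda)+\dim\cR+\chi$.

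The locus where $f$ is injective on $D^{-\infty}$ is open. There $\ker f$ has $\ell=0$, hence all $T_i\leq0$, so it is zero. On this locus the lattice $M$ with $M/\Lambda=f(D^{-\infty})$ depends algebraically on the point. Since $f(D)\subseteq\wt M/\wt\Lambda$, we have $\len(M/M^i)\leq c_i(\mu)$, with equality for all $i$ if and only if $f$ is good. In other words, the Hodge type of $M$ is $\preceq\mu$, and $f$ is good if and only if it equals $\mu$. So the good locus $\mathcal{H}^\circ$ is open. It is nonempty because, by Theorem \ref{known}(2), $Y$ contains a $J$-translate of the lattice from Theorem \ref{thmex}.

The morphism $\mathcal{H}^\circ\to X_\mu(b)$ has image $S_{Y,\cR}$. The fibre over a point $M$ of the image consists of the pairs of a point $D\in\cR$ and an isomorphism $D\cong D(M)$. It is a $\Gamma$-torsor. Hence
$$\dim S_{Y,\cR}=d(b,\lambda)+\chi+\dim\cR-\dim\Gamma,$$
and this equals $d(b,\mu)+e(\cR)$ by (\ref{quad}).
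\end{proof}

A bounded set of lattices $M$ gives a bounded set of lattices $\Lambda(M)$. So the sets $S_{Y,\cR}$ form a locally finite covering of $X_\mu(b)$.

\begin{proof}[Proof of Theorem \ref{thm1}]
We saw after Lemma \ref{lemcore} that (\ref{cond}) is necessary. It is sufficient by Theorem \ref{thmex}. If $\cR$ is the orbit of $D$, then $X_\mu(b)_D=\bigcup_YS_{Y,\cR}$ and $\dim\cR-\dim\Gamma=-\dim\Aut(D)$. Proposition \ref{propfam} gives the dimension.
\end{proof}

\section{Counting irreducible components}
Proposition \ref{propfam} implies that $e(\cR)\leq0$ for all families. Let $\mathcal{B}(\mu,\lambda)$ be the set of families with $e(\cR)=0$, and let
$$C_{\mu\lambda}(z)=\sum_{\cR\in\mathcal{B}(\mu,\lambda)}z^{\ell(\cR)}.$$
We have $C_{\lambda\lambda}=1$, and we put $C_{\mu\lambda}=0$ unless $\lambda\preceq\mu$.

\begin{prop}\label{propirr}
The map $(Y,\cR)\mapsto\overline{S_{Y,\cR}}$ is a $J$-equivariant bijection from $\Irr X_\lambda(b)\times\mathcal{B}(\mu,\lambda)$ to $\Irr X_\mu(b)$. In particular,
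$$\sum_{Z\in J\backslash\Irr X_\mu(b)}z^{\ell(Z)}=C_{\mu\lambda}(z).$$
\end{prop}
\begin{proof}
The map is well defined and surjective by Proposition \ref{propfam} and the equidimensionality of $X_\mu(b)$. The sets $S_{Y,\cR}$ for different $\cR$ are disjoint. For general $M\in S_{Y,\cR}$, the lattice $\Lambda(M)$ lies on no component other than $Y$. So the map is injective. The last assertion follows from Theorem \ref{known}(2).
\end{proof}

To compute $C_{\mu\lambda}$ we need one more property of the case where $\nu$ is integral. Then $\lambda=\nu$, and the components $Y$ are single lattices $\Lambda$.

\begin{lemma}\label{lemint}
Let $\nu$ be integral. For every tight lattice $\Lambda$ and every family $\cR$, the intersection of all $M\in S_{\Lambda,\cR}$ is $\Lambda$.
\end{lemma}
\begin{proof}
Choose a basis of $\Lambda$ with $\Phi e_l=t^{\nu_l}e_l$, and let $D\in\cR$. Then $Q_\Lambda$ is a direct sum of gauges $Q_l$, and $\Hom(D,Q_\Lambda)$ is the product of the connected groups $\Hom(D,Q_l)$. Let $x=(x_l)\in N/\Lambda$ lie in $f(D^{-\infty})$ for all good $f$. Fix $l$ and a good $f=(f_1,\dotsc,f_h)$, with associated lattice $M$.

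The lattice $\Lambda+t^{-1}\cO e_l$ is tight, so it is not contained in $M$. Therefore $(f_j)_{j\neq l}$ is already injective on $D^{-\infty}$. So there is a unique $w\in D^{-\infty}$ with $f_j(w)=x_j$ for all $j\neq l$. Now vary $f_l$ and keep the other components fixed. On a dense open set $f$ remains good, and there $f_l(w)=x_l$. A homomorphism which is constant on a dense subset is zero. Hence $x_l=0$.
\end{proof}

Let $\mu^*=(-\mu_h,\dotsc,-\mu_1)$. For integral dominant $\nu$ let
$$p_\nu(z)=\prod_{i\in\mathbb{Z}}\prod_{j=1}^{m_i(\nu)}\frac1{1-z^j}.$$

\begin{prop}\label{proporth}
Let $\mu$ and $\mu'$ be integral dominant coweights with the same sum. Then
$$\sum_\eta z^{|\eta|}\dim\Hom_{GL_h}(V_\mu\otimes V_\eta,V_{\mu'}\otimes V_\eta)=\sum_\nu C_{\mu\nu}(z)\,p_\nu(z)\,C_{\mu'^*\nu^*}(z),$$
where $\eta$ runs through the partitions with at most $h$ parts and $\nu$ through the integral dominant coweights.
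\end{prop}
\begin{proof}
Fix $n\geq0$ and let $d=\langle\rho,\mu+\mu'\rangle$. We consider the admissible set
$$\mathcal{Z}=\{(g,M')\mid g\in Kt^\mu K,\ M'\in X_{\mu'}(g),\ M'\subseteq M_0,\ \len(M_0/M')=n\}.$$
It is a correspondence between moduli spaces of local shtukas, of the kind studied in \cite{XZ}. We normalize the Haar measure on $G(F_s)$ by $\vol G(\cO_{F_s})=1$ and use the counting measure on lattices. Let $\vol_s$ be the resulting volume of the set of $F_s$-rational points of an admissible set. If such a set has dimension at most $d$, and has $c$ components of dimension $d$, then the Lang-Weil estimate gives $\vol_s=(c+o(1))q^{sd}$. Here and below, $s$ tends to infinity through the multiples of a suitable integer.

\medskip
{\bf Claim 1.} $q^{-sd}\vol_s\mathcal{Z}$ tends to the coefficient of $z^n$ on the left hand side.

Let $1_\eta$ be the characteristic function of the double coset of $t^\eta$ in $G(F_s)$, and let $v_\eta$ be its volume. For $x,y$ in this double coset, the integral $\int1_\mu(g)1_{\mu'}(x^{-1}gy)\,dg$ does not depend on $x$ and $y$. Integrating over $x$ and $y$ shows that it is equal to $v_\eta^{-2}\int(1_\mu*1_\eta)(1_\eta*1_{\mu'})$. We apply this with $M'=xM_0$ and $y=\sigma(x)$. Writing $1_\mu*1_\eta=\sum_\kappa g^\kappa_{\mu\eta}1_\kappa$, we obtain
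$$\vol_s\mathcal{Z}=\sum_{|\eta|=n}\sum_\kappa g^\kappa_{\mu\eta}\,g^\kappa_{\mu'\eta}\,v_\kappa/v_\eta.$$
By \cite[II (4.3), V (2.6)]{Mac}, $g^\kappa_{\mu\eta}$ is a polynomial in $q^s$ of degree at most $\langle\rho,\mu+\eta-\kappa\rangle$. Its coefficient in this degree is the multiplicity of $V_\kappa$ in $V_\mu\otimes V_\eta$. As $v_\kappa\sim q^{s\langle2\rho,\kappa\rangle}$, the claim follows.

\medskip
We now decompose $\mathcal{Z}$ into finitely many parts $\mathcal{Z}_{[b]}$ according to the $\sigma$-conjugacy class of $g$. The fibres of $\mathcal{Z}_{[b]}\to[b]\cap Kt^\mu K$ have dimension at most $d(b,\mu')$. By Theorem \ref{known}(3) we have $\dim\mathcal{Z}_{[b]}\leq d-\defe(b)$. So only the classes $b=t^\nu$ with $\nu$ integral and $\nu\preceq\mu,\mu'$ contribute to the limit.

\medskip
{\bf Claim 2.} For such $b$, the number $q^{-sd}\vol_s\mathcal{Z}_{[b]}$ tends to the coefficient of $z^n$ in $C_{\mu\nu}\,p_\nu\,C_{\mu'^*\nu^*}$.

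For $g\in G(F_s)$, the largest tight sublattice of an $F_s$-rational lattice is again rational, by uniqueness. Write $\Lambda(M_0)=xM_0$ and transport all data by $x^{-1}$. As $G(F_s)$ is unimodular, the substitution $(g,x)\mapsto(x^{-1}g\sigma(x),x^{-1})$ preserves the measure. Thus $\vol_s\mathcal{Z}_{[b]}=\vol_s\mathcal{Z}'$, where $\mathcal{Z}'$ is the admissible set of triples $(g,M,M')$ with $g\in[b]\cap Kt^\nu K$ and
$$M\in X_\mu(g),\quad\Lambda(M)=M_0,\quad M'\in X_{\mu'}(g),\quad M'\subseteq M,\quad\len(M/M')=n.$$
By Theorem \ref{known}(3) and (4), the set $[b]\cap Kt^\nu K$ has dimension $\langle2\rho,\nu\rangle$ and is one orbit under $\sigma$-conjugation by $K$. So $\mathcal{Z}'$ is the union of the $K$-translates of its fibre over $b$.

Duality identifies $X_{\mu'}(b)$ with the variety for $\mu'^*$ and the dual isocrystal, and it preserves tightness. Hence $M'$ is contained in a smallest tight lattice $\Lambda'$. The variety $X_{\mu'}(b)$ is decomposed into the corresponding sets $S'_{\Lambda',\cR'}$, where $\cR'$ is a family for $(\mu'^*,\nu^*)$. By Lemma \ref{lemint} the sum of all $M'\in S'_{\Lambda',\cR'}$ is $\Lambda'$.

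The fibre of $\mathcal{Z}'$ over $b$ is covered by finitely many products $S_{M_0,\cR}\times S'_{\Lambda',\cR'}$. We have
$$d=\langle2\rho,\nu\rangle+d(b,\mu)+d(b,\mu').$$
So such a product contributes to dimension $d$ only if $e(\cR)=e(\cR')=0$ and $M'\subseteq M$ on a dense subset. The last condition is closed, so it then holds on the whole product. By Lemma \ref{lemint} and its dual, this is equivalent to $\Lambda'\subseteq M_0$. In that case the condition on the length becomes
\begin{equation}\label{lengths}
\ell(\cR)+\len(M_0/\Lambda')+\ell(\cR')=n.
\end{equation}

A tight lattice $\Lambda'\subseteq M_0$ is a sum of $F$-rational lattices in the isoclinic summands of $N$. Its orbit under the stabilizer $\prod_iGL_{m_i(\nu)}(\cO_F)$ of $b$ in $K$ is given by its elementary divisors. These form partitions $\eta^{(i)}$ with at most $m_i(\nu)$ parts. The generating series of such orbits by colength is $p_\nu(z)$.

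For each choice of $\cR\in\mathcal{B}(\mu,\nu)$, $\cR'\in\mathcal{B}(\mu'^*,\nu^*)$ and $(\eta^{(i)})$ satisfying (\ref{lengths}), take the union of the $K$-translates of $\{b\}\times S_{M_0,\cR}\times S'_{\Lambda',\cR'}$. This is the subset of $\mathcal{Z}'$ where the three invariants take the chosen values. It is admissible, since $\eta^{(i)}$ is determined by the numbers $\gamma_i\bigl(t^a(\wt{M_0}/\wt{\Lambda'})\bigr)$ for $a\geq0$. It is irreducible because $K$ is connected. Its fibres over $[b]\cap Kt^\nu K$ are finite unions of copies of the product, so it has dimension $d$. These subsets are pairwise disjoint, and their complement has smaller dimension. This proves Claim 2 and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{propirr} it remains to show that $C_{\mu\lambda}=\Ko_{\mu\lambda}$. Let $s_\mu$ and $P_\nu$ be the Schur and Hall-Littlewood Laurent polynomials in $x_1,\dotsc,x_h$, so that $s_\mu=\sum_\nu\Ko_{\mu\nu}(z)P_\nu$. By the Weyl integration formula and the Cauchy identity, the left hand side in Proposition \ref{proporth} is the constant term in $x$ of
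$$\frac{s_\mu(x)s_{\mu'}(x^{-1})}{h!\,(1-z)^h}\prod_{i\neq j}\frac{1-x_i/x_j}{1-zx_i/x_j}.$$
For the scalar product defined by this expression, the $P_\nu$ are orthogonal, and $P_\nu$ has squared norm $p_\nu(z)$; see \cite[VI.9]{Mac} with $q=0$. So the left hand side equals $\sum_\nu\Ko_{\mu\nu}\,p_\nu\,\Ko_{\mu'\nu}$.

We conclude as in the Lusztig-Shoji algorithm. Restrict all indices to the finite set of integral dominant coweights below a given one. Let $C'=(C_{\mu^*\nu^*})$ and let $p$ be the diagonal matrix with entries $p_\nu$. We have shown that $CpC'^{\,T}=\Ko p\Ko^T$, that is,
$$\Ko^{-1}C=p\,\Ko^T(C'^{\,T})^{-1}p^{-1}.$$
The left side is lower unitriangular and the right side is upper unitriangular. Hence $C=\Ko$.
\end{proof}

\begin{kor}
Every $M\in X_\mu(b)$ contains a tight lattice of colength at most $\langle\rho,\mu-\lambda\rangle$. There is exactly one $J$-orbit of irreducible components whose general points contain no tight lattice of smaller colength.
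\end{kor}
\begin{proof}
The variety $X_\lambda(b)$ is closed in $X$, and the sublattices of colength at most $c$ in a given lattice form a projective variety. Thus the condition $\len(M/\Lambda(M))\leq c$ is closed, and $\len(M/\Lambda(M))\leq\ell(Z)$ for every point $M$ of a component $Z$. The polynomial $\Ko_{\mu\lambda}$ is monic of degree $\langle\rho,\mu-\lambda\rangle$ by \cite[III (6.5)]{Mac}. Now apply Theorem \ref{thm2}.
\end{proof}

\begin{ex}
We return to the two examples at the end of \cite{V1}. There $h=5$ and $b$ is superbasic of slope $4/5$, so $\lambda=(1,1,1,1,0)$ and $d(b,\lambda)=0$. We shift the gauges $U_j$ of Example \ref{exU} so that $T_1(U_j)=1$. They are dominoes with $\gamma_0=\gamma_2=1$, $\gamma_1=j-1$ and $\Aut(U_j)=\mathbb{G}_m$.

For $\mu=(2,1,1,0,0)$ we have $T_1=1$ and $m_1(\mu)=2$. By Theorem \ref{thm1}, $U_j$ occurs if and only if $j\leq3$, and then its stratum has the full dimension $3$. As $\Ko_{\mu\lambda}=z+z^2+z^3$, these strata give all three orbits of components.

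For $\mu=(2,2,0,0,0)$ we have $T_1=2$ and $\Ko_{\mu\lambda}=z^2+z^4$. So the two orbits found in \cite{V1} are distinguished by $\ell(Z)=2$ and $\ell(Z)=4$. The generic domino of the first is $U_1\oplus U_1$, with automorphism group $GL_2$.
\end{ex}

\end{document}
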